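# GEOMETRICAL OPTICS, $C^{1,\alpha}$ DOMAINS, AND THE HODGE LAPLACIAN

Claude

*Autonomous unpublished manuscript*

**Abstract.** We ask how much boundary regularity is needed for high frequency waves to follow rays, when the waves are differential forms satisfying the absolute or the relative boundary condition. This includes the Neumann problem and Maxwell's equations. In the plane the critical class is $C^{1,2/3}$: energy travels along generalized rays in every $C^{1,\alpha}$ domain if $\alpha>2/3$, and not if $\alpha<2/3$. In higher dimensions we prove the positive statement for $\alpha>\sqrt3-1$. In every dimension, and for every $\alpha<2/3$, we construct $C^{1,\alpha}$ domains in which a singularity remains at rest at a boundary point.

## 1. Introduction

Let $\Omega\subset\mathbb R^n$, $n\ge2$, be a bounded Lipschitz domain with outward unit conormal $\nu$. Write $d$ for the exterior derivative, $\delta$ for its formal adjoint and $\vee$ for the interior product, and put
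$$X_A(\Omega)=\{u\in L^2(\Omega,\Lambda^*):\ du,\ \delta u\in L^2,\ \nu\vee u|_{\partial\Omega}=0\}.\tag{1.1}$$
This space is a module over $\operatorname{Lip}(\overline\Omega)$ and embeds in $H^{1/2}$. The operator $D_A=d+\delta$ is self-adjoint on it, and $H=D_A^2$ is the realization of $-\Delta$ with the absolute boundary condition; see [MTV] for these facts. On $0$-forms $H$ is the Neumann Laplacian, and on $n$-forms it is the Dirichlet Laplacian. On coclosed $1$-forms in $\mathbb R^3$, the equation
$$(\partial_t^2+H)u=0\tag{1.2}$$
governs the magnetic field in a perfectly conducting cavity. The Hodge star operator transfers everything below to the relative boundary condition.

Mitrea, Taylor and Vasy [MTV] proved that
$$X_A(\Omega)\subset H^1(\Omega,\Lambda^*)\tag{1.3}$$
on almost convex domains, partly as a step toward showing that the singularities of solutions of (1.2) follow rays. Vasy [V2] completed that program on manifolds with corners, extending the scalar theory of [MS], [L] and [V1]. These propagation theorems assume that the boundary faces are smooth. Our concern is how rough a face can be.

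As is usual at low regularity, we pose the question in terms of energy. Let $h_j\to0$, let $f_j$ be unit vectors in $L^2$ whose spectrum with respect to $h_j\sqrt H$ lies in $[1,2]$, and extend $u_j(t)=e^{-it\sqrt H}f_j$ by zero to $\mathbb R^n$. Along a subsequence there is a positive measure $\mu$, the semiclassical measure (cf. [Z]), such that
$$\int\bigl(a(t,x,-ih_j\nabla)u_j,u_j\bigr)\,dt\longrightarrow\int a\,d\mu,\qquad a\in C_c^\infty(\mathbb R^{1+2n}).\tag{1.4}$$

To define rays, let $\partial\Omega$ be of class $C^{1,\alpha}$, $1/2<\alpha<1$. Extend $\nu$ to a $C^\alpha$ field and put $P=I-\nu\otimes\nu$. A *test field* is a vector field $X\in C^\alpha(\overline\Omega)\cap C^1(\Omega)$, tangent to $\partial\Omega$, such that $|\nabla X|\le C\operatorname{dist}(\cdot,\partial\Omega)^{\alpha-1}$ and each $P\partial_lX$ extends continuously to $\overline\Omega$. The choice of extension of $\nu$ is immaterial. Lemma 4.3 shows that test fields span every tangent plane. The expression $\theta\cdot\nabla_\theta X$ makes sense in $\Omega$, and also on $\partial\Omega$ when $\theta$ is tangent.

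A *generalized ray* is a Lipschitz curve $\gamma$ in $\overline\Omega$, with $|\dot\gamma|=1$ a.e., such that for every test field $X$ the function $X(\gamma)\cdot\dot\gamma$ has an absolutely continuous representative and
$$\frac{d}{dt}\bigl(X(\gamma)\cdot\dot\gamma\bigr)=\dot\gamma\cdot\nabla_{\dot\gamma}X\quad\text{a.e.}\tag{1.5}$$
This says that the acceleration is normal to the boundary. Such a curve is straight in $\Omega$, is reflected specularly at transversal contacts, and follows geodesics when it runs in $\partial\Omega$. As in [L] and [V1], gliding is allowed whatever the sign of the curvature.

We say that *geometrical optics holds* in $\Omega$ if, for every $\mu$ as in (1.4) and every $T>0$, there is a probability measure $\mathbf p$ concentrated on generalized rays such that
$$\int a\Bigl(t,x,\frac{\xi}{|\xi|}\Bigr)d\mu=\int\!\!\int_0^Ta\bigl(t,\gamma(t),\dot\gamma(t)\bigr)\,dt\,d\mathbf p(\gamma),\qquad a\in C_c\bigl((0,T)\times\mathbb R^n\times S^{n-1}\bigr).\tag{1.6}$$
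Propagation statements of this kind underlie the geometric control theorem of Bardos, Lebeau and Rauch [BLR]. For the Dirichlet problem they were obtained by Gérard and Leichtnam [GL] for eigenfunctions of convex $C^{1,1}$ domains, by Burq [B] for $C^3$ domains, and by Burq, Dehman and Le Rousseau [BDL] for $C^2$ domains. Those proofs use Rellich's bound on the normal derivative. It has no counterpart for the Neumann problem, where traces lose a third of a derivative even in a disk; cf. Tataru [Ta]. This loss has a geometric consequence.

**Example** (heuristic). A whispering gallery mode of wavelength $h$ in the disk occupies a layer of width $h^{2/3}$. Corrugate the circle at half this wavelength, with the amplitude $h^{1+\alpha}$ permitted by a $C^{1,\alpha}$ bound. Under the Neumann condition the mode is then scattered backward at the rate $h^{\alpha-2/3}$. For $\alpha<2/3$ it should be unable to move.

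We show that this picture is correct, and that in the plane it gives the exact threshold. *Geometrical optics holds, in all degrees, in every bounded $C^{1,\alpha}$ domain if $n=2$ and $\alpha>2/3$, or if $n\ge3$ and $\alpha>\sqrt3-1=0.732\ldots$* (Theorem 4.1). *For all $n\ge2$ and $\alpha<2/3$ it fails, in every degree $k\le n-1$, in domains arbitrarily $C^{1,\alpha}$-close to any given smooth one* (Theorem 5.1). In the planar examples (1.3) can hold, so that (1.3) alone does not ensure propagation. We do not settle $\alpha=2/3$, nor $2/3<\alpha\le\sqrt3-1$ when $n\ge3$. The positive theorem concerns energy, and we make no claim about $C^\infty$ wave front sets.

The main new estimate is that Tataru's trace bound survives on planar $C^{1,\alpha}$ domains for $\alpha>2/3$. It comes from a Morawetz identity [Mo] whose multiplier is built from the solution and vanishes on the boundary. This adapts the interaction identities of Planchon and Vega [PV] and of Colliander, Grillakis and Tzirakis [CGT]. We also use the fact that $C^{1,\alpha}$ hypersurfaces carry a connection when $\alpha>1/2$, which is familiar from the theory of isometric embeddings [DI]. The counterexamples are related to guided waves on gratings [BS], and to the localization by Hölder continuous coefficients found by Castro and Zuazua [CZ].

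In §2 we compare $H$ with the Hodge Laplacian of a domain smoothed at the scale of the wavelength. In §3 we prove the sharp planar estimate. Geometrical optics is established in §4, and the counterexamples are built in §5.

## 2. The Hodge Laplacian on $C^{1,\alpha}$ domains

In §§2–4 we assume $\partial\Omega\in C^{1,\alpha}$ with $2/3<\alpha<1$, and $h>0$ is small. Constants implied by $\lesssim$ are independent of $h$ and locally uniform in the spectral parameter $z\in(0,\infty)$. Unmarked norms are $L^2$ norms.

Take a Whitney partition of unity $\{\psi_Q\}$ on $\mathbb R^n\setminus\partial\Omega$ and boundary points $x_Q$ nearest to $Q$. Near $\partial\Omega$ put
$$\rho(x)=\sum_Q\psi_Q(x)\,\nu(x_Q)\cdot(x_Q-x).$$
Neighboring affine functions differ by $O((\operatorname{diam}Q)^{1+\alpha})$ on $Q$. Hence $\rho\in C^{1,\alpha}$, $\nabla\rho=-\nu$ on $\partial\Omega$, and $|\nabla^j\rho|\lesssim|\rho|^{1+\alpha-j}$ for $j\ge2$. Continue $\rho$ smoothly, positive in $\Omega$ and negative outside $\overline\Omega$.

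Let $\rho_h$ be obtained by mollifying $\rho$ at scale $h$ and patching with a cutoff, so that $\rho_h=\rho$ where $|\rho|\ge h$. Set $\Omega_h=\{\rho_h>0\}$ and, on $\Omega_h$,
$$r=\rho_h+h,\qquad w=(h/r)^{1-\alpha/2},\qquad \ell=h^{2/(2+\alpha)}.\tag{2.1}$$
Then $|\rho_h-\rho|+h|\nabla(\rho_h-\rho)|\lesssim h^{1+\alpha}$, and
$$|\nabla\rho_h|=1+O(r^\alpha),\qquad|\nabla^j\rho_h|\lesssim r^{1+\alpha-j}\quad(j\ge2).\tag{2.2}$$
We write $H_h$ for the absolute Hodge Laplacian of $\Omega_h$.

Fix a smooth vector field $E$ with $E\cdot\nabla\rho\ge1$ near $\partial\Omega$. Sliding along its integral curves gives a $C^1$ diffeomorphism $\Phi:\Omega_h\to\Omega$ with $\rho\circ\Phi=\rho_h$. It is the identity for $\rho\ge h$, and its differential is $I+O(h^\alpha)$. We identify forms on the two domains by $\Phi^*$. The Dirac operator of $\Omega$ then becomes $d+\tilde\delta$, where
$$\tilde\delta=B^{-1}\delta B,\qquad |B-I|\lesssim h^\alpha,\qquad B=I\ \text{ for }\rho\ge h.\tag{2.3}$$
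Here $B$ is the matrix field that represents the transported inner product.

Call a weight $W>0$ *temperate* if $|h\nabla W|\lesssim W$ and $W(x)\lesssim\langle(x-x')/h\rangle^MW(x')$ for some fixed $M$. Powers of $r$ are temperate.

**Lemma 2.1.** *Let $W$ be temperate. On either $\Omega$ or $\Omega_h$, if $v=\psi(hD_A)f$, where $\psi$ is a Schwartz function or $\psi(t)=(t\pm i)^{-1}$, then*
$$\|Wv\|+\|Wh\,dv\|+\|Wh\,\delta v\|\lesssim\|Wf\|.\tag{2.4}$$
*If the spectrum of $v$ with respect to $h^2H_h$ lies in a fixed bounded set, then for every $j$,*
$$\|W(h\nabla)^jv\|\lesssim\|Wv\|,\qquad h^{1/2}\|(h\nabla)^jv\|_{L^2(\partial\Omega_h)}\lesssim\|wv\|.\tag{2.5}$$

*Proof.* Since $X_A$ is a Lipschitz module and $\|[D_A,\chi]\|\le\|\nabla\chi\|_\infty$, the group $e^{itD_A}$ has propagation speed at most one. Decomposing into cubes of side $h\langle t\rangle$ gives $\|We^{ithD_A}W^{-1}\|\lesssim\langle t\rangle^M$. Integrating against $\hat\psi$ bounds $\|Wv\|$, and likewise $\|WhD_Av\|$. The identity $\|D_Au\|^2=\|du\|^2+\|\delta u\|^2$, applied to $Wv$, completes (2.4).

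By (2.2) the domains $h^{-1}\Omega_h$ are uniformly smooth. Local elliptic regularity for the absolute boundary problem ([T], Chapter 5) therefore bounds $\|W(h\nabla)^jv\|$ by $C\sum_{i\le j}\|W(h^2H_h)^iv\|$. Now use (2.4) and the trace inequality. ∎

Let $\Pi v=\nu\vee(\nu\wedge v)$ be the tangential part of $v$ on $\partial\Omega_h$. Differentiating $\nu\vee v=0$ along the boundary, we can write the conditions $\nu\vee v=\nu\vee dv=0$ as
$$(I-\Pi)v=0,\qquad\Pi\,\partial_\nu v=\mathcal Sv,\tag{2.6}$$
where $\mathcal S$ is linear in $\nabla\nu$. In particular $\mathcal S=O(h^{\alpha-1})$.

**Proposition 2.2.** *Suppose $(h^2H_h-z)v=hf$ and $\|v\|+\|f\|\le1$. Then*
$$\|(\rho_h+\ell)^{-\alpha/2}\,\nabla\rho_h\cdot h\nabla v\|\lesssim1,\tag{2.7}$$
$$\|wv\|^2\lesssim h/\ell,\qquad\|r^{\alpha-1}v\|\lesssim\ell^{\alpha-1}.\tag{2.8}$$

*Proof.* Elliptic regularity gives $\|h\nabla v\|+h^{1/2}\|v\|_{L^2(\partial\Omega_h)}\lesssim1$. Let $m(y)=(y+\ell)^{1-\alpha}-\ell^{1-\alpha}$ and $X=m(\rho_h)\nabla\rho_h$. This field vanishes on $\partial\Omega_h$, and by (2.2),
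$$\nabla X=m'\,\nabla\rho_h\otimes\nabla\rho_h+O(1),\qquad\operatorname{div}X=m'+O(1).$$
Pair the equation with $2X\cdot\nabla v+m'v$ and integrate by parts, component by component. With $v'=\nabla\rho_h\cdot h\nabla v$, we get
$$2\int m'|v'|^2+h\int m''\operatorname{Re}\langle v,v'\rangle-h^2m'(0)\int_{\partial\Omega_h}\operatorname{Re}\langle v,\partial_\nu v\rangle=O(1).$$
By (2.6) the boundary term is $O((h/\ell)^\alpha)$. The choice of $\ell$ gives $h|m''|\lesssim(m')^{1/2}$, so the second term can be absorbed. This proves (2.7).

Next let $I(y)=\int_{\rho_h=y}|v|^2|\nabla\rho_h|\,dS$. Its mean over $[0,\ell]$ is $O(1/\ell)$. Its oscillation there is at most
$$\int_{\rho_h<\ell}\bigl|\operatorname{div}(|v|^2\nabla\rho_h)\bigr|\lesssim h^{-1}\ell^{\alpha/2}+h^{\alpha-1}\lesssim1/\ell.$$
Thus $I\lesssim1/\ell$ on $[0,\ell]$. Since $2-\alpha>1$ and $2\alpha-2>-1$, (2.8) follows. ∎

The first estimate in (2.8) is the case $\beta=2/(2+\alpha)$ of the *layer estimate*
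$$\|wv\|^2\lesssim h^{1-\beta}\bigl(\|v\|^2+h^{-2}\|(h^2H_\bullet-z)v\|^2\bigr),\qquad v\in\mathcal D(H_\bullet),\tag{2.9}$$
where $H_\bullet$ is $H$ or $H_h$. When $\beta<\alpha$, roughness at the scale of the wavelength has no effect on bounded time intervals.

**Proposition 2.3.** *If (2.9) holds with some $\beta\in(0,\alpha)$ for one of $H$, $H_h$, then it holds for both. Moreover, locally uniformly in $z>0$,*
$$h\,\bigl\|(h^2H-z-ih)^{-1}-(h^2H_h-z-ih)^{-1}\bigr\|\lesssim h^{\alpha-\beta}.\tag{2.10}$$

*Proof.* Work on $\Omega_h$, and let $u=(hd+h\tilde\delta\mp i)^{-1}f$ and $v=(hd+h\delta\pm i)^{-1}g$. Since $(B\tilde\delta u,v)=(Bu,dv)$, we have
$$(u,g)-(f,v)=((I-B)u,h\,dv)+((B-I)h\tilde\delta u,v).$$
By (2.3) and (2.4), this is $O(h^\alpha\|wf\|\|wg\|)$. Put $K=(1+h^2H)^{-1}$ and $K_h=(1+h^2H_h)^{-1}$. These are linear combinations of the Dirac resolvents just compared, so
$$K-K_h=h^\alpha wRw,\qquad\|R\|\lesssim1.$$

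For $\zeta=z\pm ih$, let
$$Y=(1-(1+\zeta)K)^{-1}=1+(1+\zeta)(h^2H-\zeta)^{-1},$$
and define $Y_h$ in the same way. Then
$$Y-Y_h=(1+\zeta)h^\alpha\,Y_hw\,R\,wY.\tag{2.11}$$
Suppose (2.9) holds for $H_h$; the other case is symmetric. Then $\|wY_h\|+\|Y_hw\|\lesssim h^{-(1+\beta)/2}$. Cutting the spectrum near $z$ into intervals of length $h$ also gives $\|wY_hw\|\lesssim h^{-\beta}\log(1/h)$. Multiply (2.11) on the left by $w$ and absorb the right side. This yields $\|wY\|\lesssim h^{-(1+\beta)/2}$, which is (2.9) for $H$. Then (2.11) gives (2.10). ∎

## 3. Planar domains and an interaction estimate

We have $2/(2+\alpha)<\alpha$ exactly when $\alpha>\sqrt3-1$. In the plane we can do better, and recover the exponent of the disk.

**Proposition 3.1.** *If $n=2$ and $\alpha>2/3$, then (2.9) holds for $H$ with $\beta=2/3$.*

*Proof.* **Step 1: reduction to an equation on $\mathbb R^2$.** Rescaling $h$, we may take $z=1$. Up to a remainder that is trivially estimated, a $1$-form $v$ has $h^2H$-spectrum near $1$. Then $v=hD_Av_0$, where $v_0=hD_A(h^2H)^{-1}v$ has degrees $0$ and $2$, and $\|wv\|\lesssim\|wv_0\|$ by (2.4). So it suffices to treat the scalar Neumann and Dirichlet problems, and to work near one boundary point.

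Flatten the boundary there by a conformal map $\Psi(s+iy)$, $y>0$, with $|\Psi'(0)|=1$. By the Kellogg–Warschawski theorem ([P], Theorem 3.6), $\Psi'$ is $C^\alpha$ up to $y=0$. Reflect the solution evenly or oddly, and multiply it by a cutoff that is even in $y$. With $D=-ih\nabla$, we obtain a compactly supported $u\in H^2(\mathbb R^2)$, even or odd in $y$, such that
$$(D^2-q_0^2)u=hf,\qquad\|u\|+\|f\|\lesssim1.\tag{3.1}$$
Here $q_0$ is the even extension of $|\Psi'|$, patched to equal $1$ outside a compact set. By shrinking the neighborhood we arrange that $|q_0-1|\le\eta/4$, where $\eta$ is a small absolute constant. Cauchy's estimates and the identity $\Delta|\Psi'|=|\Psi''|^2/|\Psi'|$ give $|\nabla^jq_0|\lesssim|y|^{\alpha-j}$ for $j\ge1$, and $|\Delta q_0|\lesssim|y|^{2\alpha-2}$, off the axis.

In this proof $r=|y|+h$, and $w$ is defined accordingly. Mollify $q_0$ in $|y|\le h$. The resulting even function $q$ satisfies
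$$|q-q_0|\lesssim h^\alpha1_{|y|\le h},\qquad|\nabla^jq|\lesssim r^{\alpha-j}\ \ (j=1,2),\qquad|\Delta q|\lesssim r^{2\alpha-2}\ \text{ for }|y|\ge h.\tag{3.2}$$
Set
$$\Lambda=1+\int hr^{\alpha-2}|u|^2=1+h^{\alpha-1}\|wu\|^2.$$
We will prove
$$\|wu\|^2\lesssim h^{1/3}\Lambda.\tag{3.3}$$
The right side equals $h^{1/3}+h^{\alpha-2/3}\|wu\|^2$, so this implies the proposition.

**Step 2: linear estimates.** Use the multiplier $2m(y)\partial_y+m'(y)$, with $m$ as in Proposition 2.2 and extended to be odd. Since $m\,\partial_y(q_0^2)$ is bounded, the same calculation gives
$$\|(|y|+\ell)^{-\alpha/2}D_yu\|\lesssim1,\qquad\|r^{\alpha-1}u\|\lesssim\ell^{\alpha-1}.\tag{3.4}$$
As $3\alpha/2>1$, it follows that $\|(|y|+\ell)^{\alpha/2}r^{\alpha-1}u\|\lesssim1$.

Define a local norm by
$$[F](x)^2=\int\langle\tau\rangle^{-6}|F(x+h\tau)|^2\,d\tau.$$
The map $F\mapsto[F]$ is bounded on all the weighted $L^2$ spaces used here, since each squared weight changes by a factor $O(\langle\tau\rangle^3)$ under translation by $h\tau$. Put
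$$G=[f]+r^{\alpha-1}[D_yu]+hr^{\alpha-2}[u].$$
The preceding bounds and the Cauchy–Schwarz inequality give
$$\int(G+[G])\,[u]\lesssim\Lambda,\qquad\|hG\|\lesssim h^\alpha.\tag{3.5}$$

Let $e_1=(1,0)$. Let $b(\xi)$ be smooth, constant near infinity, and zero on the disks of radius $\eta$ about $\pm e_1$. On its support, $\xi_y$ and $|\xi|^2-q(x)^2$ have no common zero. For each fixed $x$ we can therefore write
$$b=b_1\xi_y+b_2\,(|\xi|^2-q(x)^2),$$
with $b_1\in C_c^\infty$ and $b_2$ a symbol of order $-2$, uniformly in $x$. Their convolution kernels are square integrable against every polynomial weight. By (3.1) and (3.2),
$$|b(D)u|\lesssim[D_yu]+h[f]+hr^{\alpha-1}[u].\tag{3.6}$$

Choose $\chi\in C_c^\infty$, radial about $e_1$, equal to $1$ for $|\xi-e_1|\le\eta$ and supported in $|\xi-e_1|\le2\eta$. Then $v=\chi(D)u$ is the part of $u$ that moves to the right, almost parallel to the boundary. Taylor's formula gives
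$$\bigl|\chi(D)(q^2u)-q^2\chi(D)u\bigr|\lesssim h|\nabla q|\,|(\nabla\chi)(D)u|+h^2r^{\alpha-2}[u].$$
Applying (3.6) to $\nabla\chi$, we obtain
$$(D^2-q^2)v=g,\qquad|g|\lesssim hG.\tag{3.7}$$

**Step 3: a pointwise inequality.** Let $\kappa(\tau)\,d\tau$ be the probability measure proportional to $\langle\eta\tau\rangle^{-12}d\tau$. To a function $F$ associate the Hilbert space valued function
$$\mathbf F(x)=F(x+h\,\cdot\,)\in L^2(\kappa\,d\tau).$$
Translation by $\tau$ has norm $O(\langle\eta\tau\rangle^6)$ on this space. So if $F$ has $D$-spectrum in $|\xi-e_1|\le2\eta$, then at every point
$$|b(D)\mathbf F|\le C_0\max_{j\le10}\ \sup_{|\xi-e_1|\le3\eta}\eta^j|\nabla^jb(\xi)|\ |\mathbf F|.\tag{3.8}$$
Here and below $C_0$ denotes constants independent of $\eta$. In the same way, $|v|\lesssim|\mathbf v|\lesssim[u]$. Put
$$M=|\mathbf v|^2,\qquad J_k=\operatorname{Re}\langle\mathbf v,D_k\mathbf v\rangle,\qquad T_{kl}=\operatorname{Re}\langle D_k\mathbf v,D_l\mathbf v\rangle,\qquad k,l\in\{s,y\}.$$
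We may assume $v\ne0$, so that $M>0$. By (3.8), $|J-Me_1|\le C_0\eta M$ and $|h\nabla M|+|T|\le C_0M$.

Fix $x$ and let $e=e(x)=|(D^2-q(x)^2)\mathbf v|(x)$. By (3.2), (3.5) and (3.7),
$$e\lesssim h[G]+hr^{\alpha-1}[u],\qquad\|e\|\lesssim h^\alpha.\tag{3.9}$$
For a real constant $c$ with $|c|\le C_0\eta$, put $a=(q(x)^2-c^2)^{1/2}$. Divide the identity
$$(\xi_s-a)(\xi_s+a)+(\xi_y-c)(\xi_y+c)=|\xi|^2-q(x)^2$$
by $\xi_s+a$ and apply (3.8). At the point $x$ this gives
$$|(D_s-a)\mathbf v|\le C_0\bigl(\eta\,|(D_y-c)\mathbf v|+e\bigr).\tag{3.10}$$

Now take $c=J_y(x)/M(x)$, and let $\mathbf v_1=(D_s-a)\mathbf v$ and $\mathbf v_2=(D_y-c)\mathbf v$. At $x$ we have $\operatorname{Re}\langle\mathbf v,\mathbf v_2\rangle=0$, and hence
$$J_sT_{yy}-J_yT_{sy}=J_s|\mathbf v_2|^2-cM\operatorname{Re}\langle\mathbf v_1,\mathbf v_2\rangle.$$
Also $|h\nabla M|\le2M^{1/2}(|\mathbf v_1|+|\mathbf v_2|)$. Differentiate $J_s=aM+\operatorname{Re}\langle\mathbf v,\mathbf v_1\rangle$ with $a$ frozen. When an inner product is differentiated, $D$ may be replaced by $D-e_1$ in both slots. So (3.8) gives
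$$|h\nabla J_s-a\,h\nabla M|\le C_0\eta M^{1/2}|\mathbf v_1|.$$
Combining these facts with (3.10), and fixing $\eta$ small, we find
$$\mathcal Q:=J_sT_{yy}-J_yT_{sy}+\tfrac14h^2\nabla J_s\cdot\nabla M\ \ge\ \tfrac18|h\nabla M|^2-CMe^2.\tag{3.11}$$

**Step 4: the interaction identity.** Equation (3.7) implies
$$|\operatorname{div}\operatorname{Re}(\bar vDv)|\le h^{-1}|g||v|,\qquad|Dv|^2-q^2|v|^2=\tfrac12h^2\Delta|v|^2+\operatorname{Re}(\bar vg),$$
$$\sum_k\partial_k\operatorname{Re}(\overline{D_kv}\,D_yv)=\tfrac12\partial_y\bigl(|Dv|^2-q^2|v|^2\bigr)+qq_y|v|^2-\operatorname{Re}(\bar g\,\partial_yv).$$
Average these over translations by $h\tau$, against $\kappa$. We claim that
$$\int|\operatorname{div}J|\lesssim\Lambda,\qquad\partial_sT_{sy}+\partial_yT_{yy}-\tfrac14h^2\partial_y\Delta M=q_yJ_s+\mathcal R,\qquad\int|\mathcal R|\lesssim\Lambda.\tag{3.12}$$
Indeed, every term containing $g$ is $O([G][u])$, once the derivative of $\operatorname{Re}(\bar vg)$ is placed on $\kappa$. The average of $qq_y|v|^2$ is $qq_yM+O(hr^{\alpha-2}[u]^2)$. Finally, (3.10) with $c=0$ gives $|qM-J_s|\lesssim[u]([D_yu]+e)$. Thus (3.12) follows from (3.5) and (3.9).

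Since $v$ is a Schwartz function and $J_s\ge M/2$, the first part of (3.12) yields
$$\sup_s\int M\,dy\lesssim\Lambda,\qquad\text{and hence}\qquad\sup M\lesssim\Lambda/h.\tag{3.13}$$
Our multiplier is the flux passing between the boundary and the given point:
$$S(s,y)=\int_0^yJ_s(s,y')\,dy'.$$
We have $|S|\lesssim\Lambda$. Because $J_y$ is odd in $y$,
$$\partial_yS=J_s,\qquad\partial_sS=-J_y+\sigma,\qquad\sigma=\int_0^y\operatorname{div}J\,dy',\qquad\int\sup_y|\sigma|\,ds\lesssim\Lambda.$$
Multiply the equation in (3.12) by $S$ and integrate. By (3.13), $\int|\sigma T_{sy}|\lesssim\Lambda^2$. Therefore
$$\int\mathcal Q=-\int q_yS\,\partial_yS+O(\Lambda^2)=\tfrac12\int S^2\Delta q+\int q_sS\,\partial_sS+O(\Lambda^2).\tag{3.14}$$

The last integral is bounded by $C\Lambda\int_{\operatorname{supp}\nabla q}r^{\alpha-1}(|J_y|+|\sigma|)$, which is $O(\Lambda^2)$ by (3.5). In the integral of $S^2\Delta q$, the region $|y|\ge h$ contributes $O(\Lambda^2)$, because $|y|^{2\alpha-2}$ is locally integrable. For $|y|\le h$ we have $|S|\lesssim hM$, so $S^2|\Delta q|\lesssim\Lambda hr^{\alpha-2}M$, which also contributes $O(\Lambda^2)$.

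By (3.9) and (3.13), $\int Me^2\lesssim\Lambda h^{2\alpha-1}$. We conclude from (3.11) and (3.14) that
$$\int|h\nabla M|^2\lesssim\Lambda^2.\tag{3.15}$$

**Step 5: conclusion.** For each $s$ we have $\sup_yM^3\lesssim\int M\,dy\int|\partial_yM|^2dy$. Thus
$$\int\sup_y|v|^6\,ds\lesssim\Lambda^3h^{-2}.$$
Since $\int w^2dy\lesssim h$, Hölder's inequality gives $\int_{\operatorname{supp}u}w^2|v|^2\lesssim h^{1/3}\Lambda$. The same bound holds for $\chi(-D)u$, by reflection in $s$.

The rest of $u$ is $b(D)u$, with $b$ as in (3.6). By (3.4), it contributes at most $C(\ell^\alpha+h^{2\alpha})\lesssim h^{1/2}$ to $\|wu\|^2$. This proves (3.3). ∎

In particular, normalized Neumann eigenfunctions of frequency $\lambda$ on such domains satisfy $\|u\|_{L^2(\partial\Omega)}\lesssim\lambda^{1/3}$, as in the smooth case [Ta].

## 4. Geometrical optics on $C^{1,\alpha}$ domains

The main positive result is the following.

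**Theorem 4.1.** *Let $\Omega\subset\mathbb R^n$ be a bounded $C^{1,\alpha}$ domain, $\alpha<1$. Assume $\alpha>2/3$ if $n=2$, and $\alpha>\sqrt3-1$ if $n\ge3$. Then geometrical optics holds in $\Omega$, for forms of every degree.*

It implies the frequency localized form of the geometric control theorem.

**Corollary 4.2.** *Let $\Omega$ be as above, and let $\omega\subset\overline\Omega$ be relatively open. Suppose every generalized ray defined on $[0,T]$ meets $\omega$. Then there are $C$ and $\lambda_0$ such that*
$$\|f\|^2\le C\int_0^T\|e^{-it\sqrt H}f\|^2_{L^2(\omega)}\,dt\tag{4.1}$$
*whenever $f$ has $\sqrt H$-spectrum in $[\lambda,2\lambda]$ with $\lambda\ge\lambda_0$.*

Indeed, if (4.1) failed, some $\mu$ would vanish over $(0,T)\times\omega$. This contradicts (1.6), since every ray spends positive time in $\omega$.

To prove the theorem, we commute the wave operator of $\Omega_h$ with products of tangent vector fields. Their derivatives are unbounded. We choose the fields so that the unbounded part always multiplies a normal derivative, which (2.7) controls. Below we allow $h=0$, with $\rho_0=\rho$ and $\Omega_0=\Omega$. Near the boundary we write $N=\nabla\rho_h/|\nabla\rho_h|$ and $P=I-N\otimes N$.

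**Lemma 4.3.** *There are smooth fields $X_1^h,\dots,X_n^h$ on $\Omega_h$, supported in a fixed collar and orthogonal to $N$, with $\sum X_j^h\otimes X_j^h=P$ near the boundary. They agree with $X_j=X_j^0$ for $\rho\ge h$, and*
$$|\nabla^iX^h_j|\lesssim r^{\alpha-i}\quad(i\ge1),\qquad\partial_lX_j^h=P\partial_lX_j^h-(X_j^h\cdot\partial_lN)N,\qquad|P\partial_lX^h_j|\lesssim1.\tag{4.2}$$
*The $X_j$ are test fields.*

*Proof.* Parametrize a collar by the flow of $-E$, with time $s$, starting from a fixed interior level surface of $\rho$. On that surface let $X$ be the projection of the $j$th coordinate vector. Continue it by
$$\partial_sX=-(X\cdot\partial_sN)N.$$
This preserves orthogonality to $N$ and inner products. The $i$th derivatives of the coefficient are $O(r^{\alpha-1-i})$, and $r$ decreases at a definite rate along the flow. Differentiating the equation and using Gronwall's inequality gives the first bound in (4.2), by induction on $i$. The identity in (4.2) follows from $X\cdot N=0$.

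We have $P\partial_sX=0$. For any other coordinate derivative $\partial$,
$$\partial_s(P\partial X)=(\partial_sP)\,\partial X-(X\cdot\partial_sN)\,\partial N=O(r^{2\alpha-2}).$$
This is integrable in $s$. Hence $P\partial X$ is bounded, and for $h=0$ it is continuous up to the boundary. Finally, multiply by a fixed cutoff. ∎

We add the fields $X^h_{n+j}=\rho_h\,\partial/\partial x_j$, $1\le j\le n$. They vanish on the boundary, have bounded gradients, and satisfy the first bound in (4.2).

*Proof of Theorem 4.1.* By Propositions 2.2, 2.3 and 3.1, the estimates (2.9) and (2.10) hold with some $\beta<\alpha$. Fix a sequence as in (1.4) and drop its index.

**Step 1: passage to $\Omega_h$.** Put $Z=ih\partial_t$, so that $Z^lu=(h\sqrt H)^lu$ for $l\in\mathbb Z$. Let $b(t)$ be a real Schwartz function with compactly supported Fourier transform. Then $U=bZ^lu$ has $Z$-spectrum in $[1/2,3]$, and
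$$(h^2H-Z^2)U=hF,\qquad F=-2ib'Z^{l+1}u+O(h).$$
Norms now include integration in $t$. By Plancherel's theorem the results of §2 apply with $z=Z^2$. Take $\varphi\in C_c^\infty(\mathbb R)$ equal to $1$ near $[1/4,9]$, and define
$$v=\varphi(h^2H_h)\,h(h^2H_h-Z^2-ih)^{-1}(F-iU),\qquad g=\varphi(h^2H_h)(F-iU)+iv.$$
The cutoff changes $v$ by $O(h)$. So (2.10) gives $v=U+o(1)$ and $\varphi(h^2H_h)U=U+o(1)$. The latter statement also applies to $b'Z^{l+1}u$. Thus
$$(h^2H_h-Z^2)v=hg,\qquad v=bZ^lu+o(1),\qquad g=-2ib'Z^{l+1}u+o(1).\tag{4.3}$$
By (2.9), $\|wv\|^2\lesssim h^{1-\beta}$ and $\|wg\|\to0$. Both $v$ and $g$ satisfy (2.5).

It follows that cutting $v$ or $g$ off at distance comparable to $h$ from the boundary changes it by $o(1)$, together with all its derivatives $(h\nabla)^j$. After this cutoff, $v$ satisfies $(D^2-Z^2)v=o(1)$ on all of $\mathbb R^{1+n}$, where again $D=-ih\nabla$. Hence $(|D|-Z)v=o(1)$. So $\mu$ is carried by $\{x\in\overline\Omega,\ 1\le|\xi|\le2\}$, and its marginal in $t$ is $dt$.

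Let $v_1,v_2$ correspond to $(b_1,l_1)$ and $(b_2,l_2)$. If $c(x,\xi)$ is a polynomial in $\xi$ with coefficients in $C(\overline\Omega)$, we obtain
$$(c(x,D)v_1,v_2)\longrightarrow\int b_1b_2\,|\xi|^{l_1+l_2}\,c\,d\mu.\tag{4.4}$$
The corresponding formula holds with $g_i$ in place of $v_i$. Bounded changes of the coefficients in $\{\rho\le h\}$ do not affect these limits.

Apply (4.4) to (2.7), with $\ell$ replaced by a fixed $\varepsilon>0$, and let $\varepsilon\to0$. We find that $\xi$ is tangent $\mu$-a.e. over $\partial\Omega$, and that
$$\sup_{t_0}\int_{|t-t_0|\le1,\ x\in\Omega}\rho^{-\alpha}|\xi\cdot\nabla\rho|^2\,d\mu<\infty.\tag{4.5}$$

**Step 2: the commutator.** Let $p(x)$ be a polynomial, and put
$$A=p(x)\,(X^h_{j_1}\cdot D)\cdots(X^h_{j_m}\cdot D),\qquad a_h(x,\xi)=p(x)\prod_{i=1}^mX^h_{j_i}\cdot\xi,\qquad a=a_0,$$
where $m\ge0$ and $1\le j_i\le2n$. The operator $A$ acts componentwise. Take $l_1=-m-1$ and $l_2=0$. By (2.5), all terms of the forms
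$$\iint_{\Omega_h}hr^{\alpha-2}|(h\nabla)^iv_1||(h\nabla)^jv_2|,\qquad h^\alpha\iint_{\partial\Omega_h}|(h\nabla)^iv_1||(h\nabla)^jv_2|\tag{4.6}$$
are $O(h^{\alpha-1}\|wv_1\|\|wv_2\|)=O(h^{\alpha-\beta})$, and so tend to zero.

Let $\mathcal B$ be either of the boundary operators $I-\Pi$ and $\Pi h\partial_\nu-h\mathcal S$ from (2.6), with $\nu$ extended as $-N$. Since $A$ is tangential, $A\mathcal Bv_1=0$ on $\partial\Omega_h$. Since $A$ is scalar, $[\mathcal B,A]$ is a polynomial in $h\nabla$ whose coefficients are $O(h^\alpha)$ there. Thus $Av_1$ satisfies the boundary conditions up to such errors. In Green's formula divided by $h$, the boundary terms are therefore of the second type in (4.6), and we get
$$\bigl(h^{-1}[D^2,A]v_1,v_2\bigr)+(Ag_1,v_2)-(Av_1,g_2)\longrightarrow0.\tag{4.7}$$

By (4.2), the operator $h^{-1}[D^2,A]$ has symbol $-2i\,\xi\cdot\nabla_xa_h$, up to terms with coefficients $O(hr^{\alpha-2})$. Moreover,
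$$\xi\cdot\nabla_xa_h=c_0(x,\xi)+(\xi\cdot\nabla\rho_h)\,c_1(x,\xi).$$
The coefficients of $c_0$ are bounded, and for $\rho\ge h$ they agree with fixed elements of $C(\overline\Omega)$. The coefficients of $c_1$ have $i$th derivatives $O(r^{\alpha-1-i})$. So (4.4) applies to $c_0$, and to the second term away from the boundary.

It remains to consider the second term, cut off to $\rho_h<\varepsilon$. Integrate by parts so that only $\nabla\rho_h\cdot D$ acts on $v_1$. For fixed $\varepsilon$, the errors are of the types (4.6). By (2.7), what is left is bounded by a finite sum of terms
$$C\bigl\|1_{\rho_h<\varepsilon}(\rho_h+\ell)^{\alpha/2}r^{\alpha-1}(h\nabla)^jv_2\bigr\|\lesssim\varepsilon^{3\alpha/2-1}+\ell^{3\alpha/2-1}.$$
Here we used (2.5) and (2.8) in the region $\rho_h<\ell$.

Let $h\to0$ and then $\varepsilon\to0$ in (4.7), using (4.3)–(4.5). With $\theta=\xi/|\xi|$ and $b=b_1b_2$, the result is
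$$\int\bigl(b'(t)\,a(x,\theta)+b(t)\,\theta\cdot\nabla_xa(x,\theta)\bigr)\,d\mu=0.\tag{4.8}$$
Over $\partial\Omega$, the factors $\theta\cdot\nabla_\theta X_j$ have the meaning given in §1. Letting $b_2\to1$, and using density and (4.5), we extend (4.8) to all $b\in C_c^\infty(\mathbb R)$.

**Step 3: superposition.** Let $\Sigma$ be the set of $(x,\theta)\in\overline\Omega\times S^{n-1}$ with $\theta$ tangent when $x\in\partial\Omega$. The map
$$\Theta(x,\theta)=\bigl(x,\,X_1(x)\cdot\theta,\dots,X_{2n}(x)\cdot\theta\bigr)\in\mathbb R^{3n}$$
is continuous and injective on $\Sigma$, so it has a Borel inverse. Write the image of $\mu$ under $(t,x,\xi)\mapsto(t,\Theta(x,\theta))$ as $dt\,d\mu_t$, where the $\mu_t$ are probability measures. Define a Borel field $V$ by
$$V\circ\Theta=\bigl(\theta,\ \theta\cdot\nabla_\theta X_1,\dots,\theta\cdot\nabla_\theta X_{2n}\bigr).$$
It is bounded over $\partial\Omega$, and $|V\circ\Theta|\lesssim1+\rho^{\alpha-1}|\theta\cdot\nabla\rho|$ over $\Omega$. Since $2-2\alpha<\alpha$, (4.5) gives $\int_0^T\!\int|V|^2d\mu_t\,dt<\infty$.

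Now (4.8) is the equation $\partial_t\mu_t+\operatorname{div}(V\mu_t)=0$ tested against polynomials on $\mathbb R^{3n}$. As the supports are bounded, the equation holds in the sense of distributions. We apply the superposition principle ([AGS], Lemma 8.1.2 and Theorem 8.2.1): a probability valued solution of the continuity equation with $V\in L^2(dt\,d\mu_t)$ is, for a.e. $t$, the time $t$ marginal of a probability measure on absolutely continuous integral curves of $V$.

Projecting these curves to their $x$ components gives a measure $\mathbf p$ satisfying (1.6). Almost every curve $\gamma$ has unit speed and satisfies (1.5) for $X_1,\dots,X_{2n}$. By (4.5) it also satisfies
$$\int_{\gamma(t)\in\Omega}\rho^{\alpha-1}|\dot\gamma\cdot\nabla\rho|\,dt<\infty.\tag{4.9}$$
The equations for $X_{n+1},\dots,X_{2n}$ show that $\gamma$ is straight in $\Omega$.

Finally, let $X$ be any test field. Write
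$$X=\sum_{j\le n}(X\cdot X_j)X_j+X',$$
so that $X'=(X\cdot N)N$ near $\partial\Omega$. Since $X\cdot N=O(\rho^\alpha)$ and $\alpha>1/2$, each $X\cdot X_j$ lies in $C^1(\overline\Omega)$, and $P\partial_lX'\to0$ at the boundary. The product rule gives (1.5) for the sum.

The function $X'(\gamma)\cdot\dot\gamma$ is continuous and vanishes on $\{t:\gamma(t)\in\partial\Omega\}$. Off this set it is $C^1$, with derivative $\dot\gamma\cdot\nabla_{\dot\gamma}X'$, which is integrable by (4.9). It is therefore absolutely continuous, with derivative zero a.e. on the contact set. This is (1.5) for $X'$, so $\gamma$ is a generalized ray. ∎

**Remark.** The dimension entered only through (2.9). In any dimension, geometrical optics holds if $\alpha>2/3$ and (2.9) holds with some $\beta<\alpha$.

## 5. Corrugated domains and singularities at rest

We now show that $2/3$ cannot be lowered.

**Theorem 5.1.** *Let $n\ge2$ and $0<\alpha<2/3$. Let $\Omega'\subset\mathbb R^n$ be a bounded smooth domain and $p\in\partial\Omega'$. There are domains $\Omega$, arbitrarily close to $\Omega'$ in $C^{1,\alpha}$, with $p\in\partial\Omega$ and $\partial\Omega\setminus\{p\}$ smooth, for which the following hold in each degree $0\le k\le n-1$.*

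*(i) There are $c>0$, numbers $\lambda_j\to\infty$, and $k$-forms $f_j$ of unit norm, supported within distance $C\lambda_j^{-c}$ of $p$, such that*
$$\|e^{-it\sqrt H}f_j-e^{-it\lambda_j}f_j\|\le C|t|\lambda_j^{-c}.\tag{5.1}$$
*Consequently geometrical optics fails in $\Omega$. Also (4.1) fails for every $T$ and every $\omega$ with $p\notin\overline\omega$.*

*(ii) There are $\sigma>0$ and a solution $u\in C(\mathbb R,L^2(\Omega,\Lambda^k))$ of (1.2) such that, for every $t$, $u(t)$ is in $H^\sigma$ near each point of $\overline\Omega\setminus\{p\}$, but not near $p$.*

Fix $\alpha<\alpha'<2/3$. For $1/h$ a large integer, put
$$\varepsilon=h^{\alpha'},\qquad3c=\tfrac23-\alpha',\qquad L=h^c.$$
Let $F$ be holomorphic, with $F(0)=0$ and $F'(\zeta)=1+\varepsilon\zeta^{2/h}$. Since $\operatorname{Re}F'>0$ on the unit disk, $F$ maps it conformally onto a corrugated disk $\mathcal G_h$. In polar coordinates, $\partial\mathcal G_h$ is the graph of a function $1+R_h$ with
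$$|R_h^{(j)}|\lesssim\varepsilon h^{1-j},\qquad j\ge0.\tag{5.2}$$

**Lemma 5.2.** *There are $z=1+o(1)$ and a nonzero $v\in C^\infty(\overline{\mathcal G_h})$ with $\partial_\nu v=0$, supported in $\{F(e^{is-y}):|s|\le L,\ 0\le y\le L\}$, such that*
$$\|(h^2\Delta+z)v\|+\|h\nabla(h^2\Delta+z)v\|\lesssim h^{1+c}\|v\|.\tag{5.3}$$

*Proof.* In the coordinates $(s,y)$, the operator $-h^2\Delta-z$ becomes $Q^{-1}A_z$, where
$$A_z=-h^2(\partial_s^2+\partial_y^2)-zQ,\qquad Q=e^{-2y}+b(y)\bigl(2\varepsilon\cos(2s/h)+\varepsilon^2e^{-2y/h}\bigr),\qquad b(y)=e^{-2y-2y/h}.$$
We impose the Neumann condition at $y=0$ and work first with functions of period $2\pi h$ in $s$. Let $\mathcal H_+$ consist of the series in $\cos(js/h)$ with $j$ odd, and $\mathcal H_-$ of the series in $\sin(js/h)$ with $j$ odd. The coefficients lie in $L^2(0,\infty)$. Both spaces reduce $A_z$. Let $E_\pm(z)$ be the bottom of the spectrum on $\mathcal H_\pm$; the essential spectrum begins at $1$. Our first aim is to separate $E_+$ from $E_-$.

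For $1/2\le z\le2$, let $e(z)$ be the lowest Neumann eigenvalue of $-h^2\partial_y^2+1-ze^{-2y}$ on $(0,\infty)$, with normalized eigenfunction $g_0>0$. A trial function of width $h^{2/3}$ shows that
$$\int\bigl(|hg_0'|^2+z(1-e^{-2y})g_0^2\bigr)dy=e(z)-1+z\lesssim h^{2/3}.\tag{5.4}$$
So half of the mass of $g_0$ lies in $y\le Ch^{2/3}$. The potential is increasing, so $g_0''$ is first negative and then positive, and therefore $g_0$ is decreasing. It follows that $g_0(0)\gtrsim h^{-1/3}$. By (5.4), $|g_0(y)-g_0(0)|\lesssim h^{-1/6}$ for $y\le h$. Hence $\int bg_0^2\gtrsim h^{1/3}$, and the trial function $g_0(y)\cos(s/h)$ gives
$$E_+(z)\le e(z)-c_1\varepsilon h^{1/3},\qquad c_1>0.\tag{5.5}$$

On $\mathcal H_-$ the corrugation acts with the opposite sign. Write $u=\sqrt2\,g(y)\sin(s/h)+u'$, where $u'$ contains the modes $j\ge3$, and use averages in $s$. Then
$$(A_zu,u)\ge e(z)\|g\|^2+z(\varepsilon-\varepsilon^2)\int b|g|^2+6\|u'\|^2-C\varepsilon\|bg\|\|u'\|.$$
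Since $0\le b\le1$, for small $h$ this yields
$$E_-(z)\ge e(z).\tag{5.6}$$

Now $E_+$ is continuous, $E_+(1/2)>0$ and $E_+(2)<0$. Choose $z$ with $E_+(z)=0$. From $Q\le(1+\varepsilon)^2$, (5.4) and (5.5), we have $(1+\varepsilon)^{-2}\le z\le1+Ch^{2/3}$. There is a unit vector $u_0\in\mathcal H_+$ with $A_zu_0=0$, while $A_z\ge c_1\varepsilon h^{1/3}$ on $\mathcal H_-$. As $\partial_su_0\in\mathcal H_-$, we can solve
$$A_zu_1=2h^2\partial_su_0,\qquad\|u_1\|\lesssim\frac{h}{\varepsilon h^{1/3}}=h^{3c}.$$
By elliptic regularity, $\|(h\nabla)^ju_0\|\lesssim1$ and $\|(h\nabla)^ju_1\|\lesssim h^{3c}$ for all $j$.

Both functions are $O(h^\infty)$, with all derivatives, in $y\ge L/2$. To see this, note that $-h^2\partial_s^2\ge1$ on $\mathcal H_\pm$ and that $1-zQ\gtrsim L$ for $y\ge L/4$. For a cutoff $\psi(y)$ supported there,
$$L\|\psi u_i\|^2\lesssim|(A_zu_i,\psi^2u_i)|+h^2\|\psi'u_i\|^2.$$
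Iterate with nested cutoffs, first for $u_0$ and then for $u_1$. Each step gains a factor $h^2L^{-3}$, a positive power of $h$.

Take $\chi\in C_c^\infty(-1,1)$ equal to $1$ on $[-1/2,1/2]$, let $\chi_L=\chi(\cdot/L)$, and put
$$v=\chi_L(y)\bigl(\chi_L(s)u_0+\chi_L'(s)u_1\bigr).$$
In $A_zv$ the terms containing $\chi_L'(s)$ cancel, and
$$A_zv=-h^2\chi_L(y)\bigl(\chi_L''(s)u_0+2\chi_L''(s)\partial_su_1+\chi_L'''(s)u_1\bigr)+O(h^\infty).$$
Relative to $\|v\|$, this has size $O(h^2L^{-2}+h^{1+3c}L^{-2}+h^{2+3c}L^{-3})=O(h^{1+c})$. The same is true after applying $h\nabla$. ∎

*Proof of Theorem 5.1.* Two smooth hypersurfaces tangent at $p$ can be patched together at a small scale $\tau$, at a cost $O(\tau^{1-\alpha})$ in $C^{1,\alpha}$. So we may assume that $p=(1,0,\dots,0)$ and that $\Omega'$ coincides near $p$ with $\{x_1^2+x_2^2<1\}$. Let $\phi$ be the polar angle in the $(x_1,x_2)$ plane, and $x''=(x_3,\dots,x_n)$.

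Put $h_j=2^{-Kj}$ and $L_j=h_j^c$ for $j\ge j_0$. To the radius of the cylinder add the functions $R_{h_j}(\phi-10L_j)$, each multiplied by a cutoff. The $j$th cutoff equals $1$ where $\max(|\phi-10L_j|,|x''|)\le2L_j$, and vanishes where this quantity exceeds $3L_j$. For $K$ large the supports are disjoint, and they accumulate only at $p$. By (5.2), the $j$th term has $C^{1,\alpha}$ norm $O(h_j^{\alpha'-\alpha})$. Taking $j_0$ large gives $\Omega$.

Let $v_j$, $z_j$ be given by Lemma 5.2, with $v_j$ rotated by the angle $10L_j$. Let $f_j$ be the normalization of
$$\chi_{L_j}(|x''|)\,v_j\,dx_3\wedge\dots\wedge dx_{k+2}\quad(k\le n-2),$$
$$\chi_{L_j}(|x''|)\,h_j\,dv_j\wedge dx_3\wedge\dots\wedge dx_n\quad(k=n-1).$$
Note that $\|h_jdv_j\|\sim\|v_j\|$ by (5.3). On the support of $f_j$ the conormal has no $x''$ component. Hence $\nu\vee f_j=\nu\vee df_j=0$, and $f_j\in\mathcal D(H)$. The cutoff in $x''$ contributes an error $O(h_j^2L_j^{-2})$, so
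$$\|(h_j^2H-z_j)f_j\|\lesssim h_j^{1+c}.$$
With $\lambda_j=\sqrt{z_j}/h_j$, this implies $\|(\sqrt H-\lambda_j)f_j\|\lesssim\lambda_j^{-c}$, and (5.1) follows.

Projecting $f_j$ onto the spectral interval $[\lambda_j-1,\lambda_j+1]$ changes it by $o(1)$. We obtain a sequence as in (1.4), with semiclassical parameter $3/(2\lambda_j)$, whose measure is carried by $\{x=p\}$ for all time. Such a measure is not a superposition of curves of unit speed, and the sequence violates (4.1). This proves (i).

For (ii), put
$$u(t)=\sum_jj^{-2}e^{-it\sqrt H}f_j=\sum_jj^{-2}e^{-it\lambda_j}f_j+\sum_jj^{-2}e_j(t).$$
We have $\|e_j(t)\|\lesssim|t|h_j^c$ and $\|e_j(t)\|_{H^{1/2}}\lesssim\|e_j(t)\|_{X_A}\lesssim h_j^{-1}$. By interpolation, the last sum converges in $H^\sigma(\Omega)$ for some $\sigma>0$.

The first sum on the right is smooth on $\overline\Omega\setminus\{p\}$. Its terms have disjoint supports of volume $O(L_j^n)$, so $j^{-2}\|f_j\|_{L^q}\to\infty$ for every $q>2$. By the Sobolev embedding theorem, this sum is not in $H^\sigma$ near $p$. ∎

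**Remark.** For $n=3$ and $k=1$ we have $\|h_j\delta f_j\|\to0$. The coclosed part of $f_j$ therefore also satisfies (5.1), and gives electromagnetic fields that remain concentrated at one point of a perfectly conducting wall.

**Remark.** Let $n=2$, let $\Omega'$ be a disk, and take $1/2<\alpha<2/3$. Then (1.3) holds on $\Omega$. Indeed, the second derivative of the Riemann map is $O(\operatorname{dist}^{\alpha-1})$, and by Hardy's inequality such a function multiplies $H^1$ into $L^2$. So the Dirichlet and Neumann problems have $H^2$ regularity, and the Hodge decomposition gives (1.3). On these domains the regularity property studied in [MTV] is present, and yet a singularity can stay at one point for all time.
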